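\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{question}{Question}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\C{\mathbb C}\def\p{\partial}
\def\N{\mathcal N}\def\E{\mathcal E}\def\B{\mathcal B}
\def\K{\mathcal K}\def\HH{\mathcal H}\def\CC{\mathcal C}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

\title[Semi-linear equations and Lipschitz metrics]
{Determination of a Lipschitz Riemannian metric from a semi-linear elliptic equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We consider $-\Delta_gu+V(x,u)=0$ on a compact manifold of dimension at least
three with a Lipschitz metric. The function $V$ is analytic in $u$, its linear
term is non-negative, and its first non-linear term has degree at least three and
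vanishes nowhere. We prove that the Dirichlet-to-Neumann map on an arbitrary
boundary patch determines the manifold, the metric and $V$, up to the natural
gauge. No geometric condition is imposed, and the cubic equation is included. At
this regularity the corresponding linear problem is open. The proof is an
induction on frequency, driven by the resonant interaction of four complex
geometric optics solutions.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $M$ be a smooth compact connected manifold of dimension $n\ge3$ with
non-empty boundary, and let $g$ be a Lipschitz continuous Riemannian metric on
$M$. Fix $\alpha\in(0,\frac12]$. We consider complex-valued functions $V$ with the
following properties.
\begin{itemize}
\item[(i)] $V(x,z)=\sum_{k\ge1}V_k(x)z^k/k!$, with convergence in $C^\alpha(M)$ for small $|z|$.
\item[(ii)] $V_1\ge0$.
\item[(iii)] For some $m\ge3$, we have $V_2=\dots=V_{m-1}=0$ and $V_m$ has no zeros on $M$.
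\end{itemize}
Examples are $q(x)z^3$, with $q$ nowhere zero, and $q(x)\sinh z$, with $q>0$.
Let $\Gamma\subset\p M$ be open and non-empty, and put
$\mathcal F_\Gamma=H^{1/2}(\p M)\cap C_c(\Gamma)$. For $f\in\mathcal F_\Gamma$ small in the
supremum norm, the problem
\begin{equation}\label{eq}
-\Delta_gu+V(x,u)=0\ \text{ in }M,\qquad u=f\ \text{ on }\p M,
\end{equation}
has a unique small solution. The local Dirichlet-to-Neumann map is given by
\[
\langle\Lambda f,\phi|_{\p M}\rangle=\int_M\big(\langle du,d\phi\rangle_g+V(x,u)\phi\big)\,dV_g,
\qquad \phi\in H^1(M),\ \ \phi|_{\p M}\in\mathcal F_\Gamma .
\]
\begin{question}
Does $\Lambda$ determine $M$, $g$ and $V$?
\end{question}
Feizmohammadi and Oksanen \cite{FO} asked this for $V$ alone, on a known smooth
manifold. They showed that a non-linearity can give uniqueness in geometries where
the linear Calder\'on problem was unsolved. The linear problem has since been
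solved for all smooth metrics \cite{OA1,CFKU}. To our knowledge it is open for
Lipschitz metrics, even if $g$ is known and only a potential is sought. This is
the natural class to consider, since it is the last one on the H\"older scale in
which unique continuation holds \cite{Mi,Pl}.

\subsection{Main results}
Let $(M_j,g_j,V^{(j)})$, $j=1,2$, be as above, with $\Gamma$ identified with an open
subset of both boundaries. The integer $m$ need not be known.

\begin{theorem}\label{t1}
Suppose that $\Lambda_1f=\Lambda_2f$ for all small $f\in\mathcal F_\Gamma$. Then there are a
$C^{1,1}_{\rm loc}$ diffeomorphism $\Phi:M_1^{\rm int}\cup\Gamma\to M_2^{\rm int}\cup\Gamma$ and a
positive function $c\in\bigcap_{p<\infty}W^{2,p}_{\rm loc}(M_1^{\rm int}\cup\Gamma)$, with
$\Phi={\rm id}$, $c=1$ and $dc=0$ on $\Gamma$, such that
\begin{equation}\label{gauge}
\Phi^*g_2=c^{\frac4{n-2}}g_1,\qquad
V^{(2)}(\Phi(x),z)=c^{-\frac{n+2}{n-2}}\big(V^{(1)}(x,cz)-z\Delta_{g_1}c\big).
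\end{equation}
\end{theorem}

The relations \eqref{gauge} say that the substitution $u_1=c\,u_2\circ\Phi$ turns one
equation into the other. The conformal factor disappears when there is no
linear term.

\begin{theorem}\label{t2}
If in addition $V_1^{(1)}=V_1^{(2)}=0$, then $\Phi$ extends to an isometry of
$(M_1,g_1)$ onto $(M_2,g_2)$, and $V^{(2)}(\Phi(x),z)=V^{(1)}(x,z)$.
\end{theorem}

We describe the proof. Near the edge of a region where the two equations are
known to agree, the linear data produce an operator $T$ that takes solutions of
one linearized equation to solutions of the other. It has a small but positive
range, and the task is to show that it is a composition operator. For smooth
metrics this is done in \cite{OA1,CFKU} by shrinking the range, using convexity
properties of the distance function. These involve curvature and are not
available here.

We use instead that $T$ preserves integrals of products of four solutions. If $T$
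acted on plane waves by $e^{\zeta\cdot x}\mapsto t(\zeta)e^{\zeta\cdot x}$, this would mean
\begin{equation}\label{model}
t(\zeta_1+\zeta_2+\zeta_3)=t(\zeta_1)t(\zeta_2)t(\zeta_3)
\end{equation}
whenever all four vectors are null. Such a relation bounds high frequencies by
lower ones, and it forces $\log t$ to be linear. We turn these two facts into an
induction that doubles, at each step, the frequency up to which $T$ is close to a
composition operator. The interacting waves are localized by treating three of
them as one function on $\R^{3n}$.

The localization needs $\Re\zeta_1,\Re\zeta_2,\Re\zeta_3$ to be linearly independent. In a
resonance of only three waves the real parts are coplanar. For this reason we do
not treat $V_2\ne0$, and we prove nothing about the purely linear problem.

\subsection{Previous literature}
Uniqueness for semi-linear equations in Euclidean domains goes back to Isakov and
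Sylvester \cite{IS}. Multiple-fold linearization was introduced for wave equations
in \cite{KLU}, and for elliptic equations in \cite{FO,LLLS}. The latter papers and
\cite{FLL} recover non-linear terms on known smooth manifolds with a product
structure, by multiplying Gaussian beams. Rigidity results on general smooth
manifolds are given in \cite{FKO}.

The smooth anisotropic Calder\'on problem with local data was solved in \cite{OA1}.
C\^arstea, Feizmohammadi, Krupchyk and Uhlmann \cite{CFKU} added lower order terms
and proved that products of two solutions are dense. Together with multiple-fold
linearization, their results give Theorem~\ref{t1} when $g_j$ and $V_1^{(j)}$ are smooth.
At Lipschitz regularity, linear uniqueness is known for isotropic conductivities
with full data \cite{CR}. It fails for H\"older metrics with local data \cite{DKN},
and for bounded measurable conductivities with full data \cite{OA2}.

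Several of our tools come from earlier work. The mixed Green kernel, the transfer
operator, paired harmonic coordinates and the scheme of the global continuation
are taken from \cite{OA1}, see also \cite{CFKU,LLS}. The cross lemma follows the method
of common bases \cite{Ze}. Proposition~\ref{packet} uses H\"ormander's $L^2$ method
\cite{Ho2}, and Lemma~\ref{dec} is modeled on the fundamental principle of Ehrenpreis
\cite{Eh}. The new steps are the localized four-wave identity, the three-wave packets
for Lipschitz coefficients, and the induction on frequency.

\subsection{Outline}
Section~\ref{s2} reduces the problem to interior data and proves a Carleman estimate.
The transfer operator is constructed in Section~\ref{s3}, and the special solutions
in Section~\ref{s4}. Section~\ref{s5} contains the induction. The theorems are proved in
Sections~\ref{s6} and~\ref{s7}.

\section{Preliminaries}\label{s2}
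We freely use $W^{2,p}$ estimates, the bounds for Green functions \cite{GW}, and unique
continuation, propagation of smallness and Runge approximation for real Lipschitz
principal coefficients \cite{ARRV,BV}. We write $B_R=B(0,R)$. A vector
$\zeta\in\C^n$ is \emph{null} if $\zeta\cdot\zeta=0$.

\subsection{Direct problem and multiple-fold linearization}
Let $v_f$ solve $(-\Delta_g+V_1)v_f=0$ with boundary value $f$, and let $\mathcal G$ be the
Dirichlet inverse of this operator. Then \eqref{eq} reads
$u=v_f-\mathcal G(V(\cdot,u)-V_1u)$. This is solved by contraction in a small ball of
$L^\infty(M)$, and the solution is analytic in $f$. The coefficient of $t$ in
$\Lambda(tf)$ is the linear Dirichlet-to-Neumann map. For $k\ge2$ the coefficient of $t^k$ in
$\langle\Lambda(tf),f\rangle$ is
\begin{equation}\label{lin}
\frac1{k!}\int_MV_k\,v_f^{k+1}\,dV_g+R_k(f).
\end{equation}
Here $R_k$ is a finite sum of integrals formed from $v_f$, $\mathcal G$ and
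$V_2,\dots,V_{k-1}$, and $R_k=0$ for $k\le m$.

\subsection{Reduction to interior data}\label{red}
From now on we assume that $\Lambda_1=\Lambda_2$.

Take boundary coordinates centered at a point of $\Gamma$ and data $f(x'/\ell)$, with
$f\in C_c^\infty$. By comparison with a Green function, the rescaled linear solutions
are $O((1+|x|)^{2-n})$. As $\ell\to0$ they converge, locally weakly in $H^1$, to the
half-space solution $v_0$ for the frozen metric. The rescaled linear
Dirichlet-to-Neumann forms therefore converge to the multiplier
$(\det g_\p)^{1/2}|\xi|_{g_\p}$, where $g_\p$ is the induced metric at the point.
Since $n\ge3$, this determines $g_\p$. For $k\le m$, the expression \eqref{lin} divided
by $\ell^n$ tends to $V_k(0)\int v_0^{k+1}/k!$ when $k\ge3$, and the integral is positive if
$0\not\equiv f\ge0$. Hence the two integers $m$ coincide, and $g_\p$ and $V_m$ agree on $\Gamma$.

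Let $\mathsf n(x')$ be the inward unit normal, which is Lipschitz, and let $\chi_t$ be a
mollifier. The map $(x',x_n)\mapsto(x',0)+x_n(\chi_{x_n}*\mathsf n)(x')$ is a $C^{1,1}$ change of
coordinates, after which $g_j=dx_n^2+g_\p$ on $x_n=0$. Attach to both manifolds the cap
$\E=\{-b(x')<x_n<0\}$, where $b$ is a small smooth bump function that is positive on a
ball. Extend $g_j$ and $V_m^{(j)}$ to $\E$ independently of $x_n$, and the other
coefficients by zero. Let $\N_j$ be the interior of the enlarged manifold, and let
$G_j$ be the Dirichlet Green function of $-\Delta_{g_j}+V_1^{(j)}$ on it.

For $f$ supported in $\E$, keep $G_1f$ on $\E$ and continue it into $M_2$ by the linear
solution with the same trace. Equality of the linear data shows that the result is a
weak solution, and so equals $G_2f$. Thus $G_1=G_2$ on $\E\times\E$.

Fix a ball $\E_0\Subset\E$ and $0\not\equiv f_0\ge0$ in $C_c^\infty(\E_0)$. Put
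\[
h_j=G_jf_0,\quad \hat g_j=h_j^{\frac4{n-2}}g_j,\quad
\hat G_j(x,y)=\frac{G_j(x,y)}{h_j(x)h_j(y)},\quad q_k^{(j)}=V_k^{(j)}h_j^{k+1}dV_{g_j}.
\]
The function $h_j$ is positive in $\N_j$ and $C^1$ up to the boundary, where it vanishes with
non-zero normal derivative. The kernel $\hat G_j$ is a Green function for
$-\Delta_{\hat g_j}+f_0h_j^{-(n+2)/(n-2)}$. In coordinates away from $\E_0$, it is a fundamental
solution of $P_j=-\dv\gamma_j\nabla$, where $\gamma_j=(\det\hat g_j)^{1/2}\hat g_j^{-1}$ is Lipschitz.
For a density $q$ with $|q|\le Ch_j^4dV_{g_j}$ and bounded compactly supported sources, set
\[
\HH_j[q](f_1,\dots,f_4)=\int_{\N_j}q\prod_{i=1}^4\hat G_jf_i .
\]
Polarize \eqref{lin} with $k=m$ and take $m-3$ of the solutions to be $h_j$. This gives
\begin{equation}\label{start}
\hat G_1=\hat G_2,\qquad \HH_1[q_m^{(1)}]=\HH_2[q_m^{(2)}]\qquad\text{for sources in }\E .
\end{equation}

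\subsection{A Carleman estimate}\label{carl}
Here $P=-\dv\gamma\nabla$ on $\R^n$, where $\gamma$ is real and symmetric and
\begin{equation}\label{near}
\|\gamma-I\|_{C^{0,1}}\le\epsilon_0,\qquad\supp\nabla\gamma\subset B_{50}.
\end{equation}
Let $k\in\{1,3\}$, $x=(x_1,\dots,x_k)\in\R^{kn}$ and $\sigma\ge1$. Let $\varphi$ be real and smooth, with
$|\nabla\varphi|\le C\sigma$ and $|\nabla^2\varphi|\le C\sigma^2$. Write $\varphi_{ij}=\nabla_i\nabla_j\varphi$ and
\begin{gather*}
D_j=e^{-\varphi}P_{x_j}e^\varphi,\qquad Z_j=\gamma(x_j)(\nabla_j-\nabla_j\varphi),\qquad Zf=(Z_1f_1,\dots,Z_kf_k),\\
[f]_j^2=|\nabla_jf_j|^2+\sigma^2|f_j|^2,\qquad
e_{ij}=\sigma^{-1}|\nabla\varphi_{ij}|+\sigma^{-2}|\nabla^2\varphi_{ij}|+\sigma^{-2}|\varphi_{ij}|^2 .
\end{gather*}

\begin{lemma}\label{basic}
If $\epsilon_0$ is small, then for $f_1,\dots,f_k\in C_c^\infty(\R^{kn})$,
\begin{multline*}
\sum_{i<j}\|D_if_j-D_jf_i\|^2+\Big\|\sum_jD_j^*f_j\Big\|^2\ge
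\frac12\sum_j\|D_jf_j\|^2+8\int\nabla^2\varphi(Zf,\overline{Zf})\\
-C\epsilon_0\sigma\sum_j\int_{|x_j|<50}[f]_j^2-C\sum_{i,j}\int e_{ij}[f]_j^2 .
\end{multline*}
\end{lemma}
\begin{proof}
The left side equals $\sum_{i,j}(\|D_if_j\|^2+c_{ij})$, where
$c_{ij}=\langle D_i^*f_i,D_j^*f_j\rangle-\langle D_jf_i,D_if_j\rangle$. We show that
$c_{ij}=8\int\varphi_{ij}(Z_if_i,\overline{Z_jf_j})$, up to the permitted errors.

Let $i\ne j$, $A=\nabla_j+\nabla_j\varphi$ and $B=\nabla_i-\nabla_i\varphi$. Then $D_j=-A\cdot\gamma(x_j)A$ and
$D_i^*=-B\cdot\gamma(x_i)B$. The commutators of the components of $A$ and $B$ are the entries
of $-2\varphi_{ij}$. Also, $A$ commutes with $\gamma(x_i)$, and $B$ with $\gamma(x_j)$. Expand $[D_j,D_i^*]$
with $A$ to the left of $B$. The terms containing both $A$ and $B$ give the main term.
The other terms contain at most one of them. They arise by differentiating
$\gamma(x_i)\varphi_{ij}\gamma(x_j)$ at most once in each of $x_i$ and $x_j$, or are quadratic in $\varphi_{ij}$.
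They are all bounded by the stated errors.

For $i=j$ drop the index, and put $Y=\gamma\nabla\varphi$ and $S=P-Y\cdot\nabla\varphi$. Then
$c_{jj}=4\Re\langle Sf,(2Y\cdot\nabla+\dv Y)f\rangle$. Since $|Sf|\le|Df|+C\sigma[f]$, replacing $\dv Y$ by
the Lipschitz function $\gamma:\nabla^2\varphi$ costs at most
$C\epsilon_0(\|Df\|^2+\sigma\int_{|x_j|<50}[f]^2)$. Integration by parts now differentiates $\gamma$ only
once, and gives
\[
8\int\nabla^2\varphi(\gamma\nabla f,\gamma\nabla\bar f)+\nabla^2\varphi(Y,Y)|f|^2
\]
up to the permitted errors. This differs from the main term by
$8\int\nabla^2\varphi(Y,\gamma\nabla|f|^2)$, which is another such error after integration by parts.
\end{proof}

Fix a small $a>0$. We shall use two scales slightly longer than the wavelength,
\[
w=\sigma^{a-1}=\sigma^{-1/\beta},\qquad w_1=\sigma^{a/2-1}=\sigma^{-1/\beta_1},\qquad 1<\beta_1<\beta .
\]
We write $A\lesssim B$ if $A\le C\sigma^{C_na}B$. Here $C_n$ depends only on $n$, while $C$ may depend on
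all fixed parameters. Set $\langle x\rangle=(|x|^2+w_1^2)^{1/2}$ and
\[
\psi(t)=\int_0^t\Big(\frac s{1+s}\Big)^{\beta-1}ds,\qquad
\mu(x)=\langle x\rangle^{\beta-2}(1+\langle x\rangle)^{-\beta}.
\]
Define $\psi_1$ and $\mu_1$ in the same way with $\beta_1$. We abbreviate $\psi(|x|)$ to $\psi$. Then
$0\le\psi'\le1$, $\psi(t)\asymp t^\beta$ for bounded $t$, $\sigma\psi(\langle x\rangle)=\sigma\psi+O(1)$, and
\[
\nabla^2\psi(\langle x\rangle)\ge(\beta-1)\mu,\qquad
|\nabla^l\psi(\langle x\rangle)|\le C\mu(1+\langle x\rangle)\langle x\rangle^{2-l},\qquad|\nabla\mu|\le C\mu/w_1 .
\]
It follows that, for $0<\theta\le1$,
\begin{equation}\label{neg}
\text{a summand $\theta\sigma\psi(\langle x\rangle)$ of $\varphi$ contributes at most
$C\sigma^{-a/2}\theta\sigma\mu$ to $e_{ij}$.}
\end{equation}

\begin{lemma}\label{one}
Given $c_0>0$, there is $C$ with the following property. If $\sigma\ge C$,
$c_0\sigma\le|\nu|\le\sigma/c_0$ and $C\epsilon_0\le\theta\le1/C$, then for compactly supported $u\in H^2$,
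\[
\theta\sigma^3\int\mu\,e^{2(\nu\cdot x+\theta\sigma\psi)}|u|^2\le C\int e^{2(\nu\cdot x+\theta\sigma\psi)}|Pu|^2 .
\]
\end{lemma}
\begin{proof}
Use Lemma~\ref{basic} with $k=1$, $\varphi=\nu\cdot x+\theta\sigma\psi(\langle x\rangle)$ and $f=e^\varphi u$. The identity
$\|(\nabla-\nu)F\|^2=\|\nabla F\|^2+|\nu|^2\|F\|^2$, applied to $F=\mu^{1/2}f$, gives
$\int\mu|Zf|^2\ge c\int\mu[f]^2$. The errors are absorbed by \eqref{neg} and $\theta\ge C\epsilon_0$.
\end{proof}

\section{The transfer operator}\label{s3}
We work in the following local setting.
\begin{itemize}
\item[(L)] Charts in $\N_1$ and $\N_2$, disjoint from $\overline{\E_0}$, are identified with a
neighborhood of $0\in\R^n$. The densities $q_j$ satisfy $|q_j|\le Ch_j^4dV_{g_j}$. There is a ball
$\B$ with $0\in\p\B$ on which $\gamma_1=\gamma_2$ and $q_1=q_2$. Moreover $\hat G_1=\hat G_2$ on $\B\times\B$, and
$\HH_1[q_1]=\HH_2[q_2]$ for sources in $\B$.
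\end{itemize}
After a linear change of variables, $\gamma_j(0)=I$ and $\B$ is tangent to $x_n=0$ from above.
Replace $\gamma_j$, $q_j$ and $\hat G_j$ by $\gamma_j(\ell x)$, $q_j(\ell x)$ and $\ell^{n-2}\hat G_j(\ell x,\ell y)$. As $\ell\to0$,
the ball $\B$ exhausts the upper half-space, and $\gamma_j\to I$ in $C^{0,1}$ on compact sets.
All constants below are independent of small $\ell$.

A \emph{joint solution} is a function $W(x_1,x_2,x_3)$ that solves the equation in each
variable. We write $W(x)=W(x,x,x)$, and $T^{\otimes3}W$ for the result of applying $T$ in each
variable.

\begin{proposition}\label{transfer}
Assume {\rm(L)} and let $0<r<10^{-2}$. There is $C_r$ such that, for small $\ell$, there are integral
operators $T,T'$ on $B_{10}$, with real kernels bounded by $C_r$ and supported in $|x-y|\le r$,
that have the following properties.
\begin{itemize}
\item[(a)] $T$ takes local solutions of $P_1v=0$ to solutions of $P_2v=0$, the domain shrinking
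by $r$. It acts as the identity on solutions in $\B$.
\item[(b)] If $W$ is a joint solution for $P_1$ on $B_{10}^3$ and $\phi\in H^2$ is supported in $B_8$, then
\[
\Big|\int q_2\,(T^{\otimes3}W)\,\phi-\int q_1\,W\,T'\phi\Big|\le
C_r\int|P_2\phi(y)|\sup_{B(y,r)^3}|W|\,dy .
\]
\end{itemize}
The same holds with the indices $1,2$ and the operators $T,T'$ interchanged.
\end{proposition}

By (a) and unique continuation, $T1=1$, and $T$ and $T'$ are inverse to each other on
solutions in a ball such as $B_7$.

\subsection{Continuation from a cross}
In this subsection a solution may be vector-valued, for a system with scalar principal part
$P_j$ and bounded zeroth order coefficients. Let $E\Subset U$ be open and bounded, with $U$
connected. A continuous function $\omega$ is an \emph{exponent} for $(E,U)$ if all solutions satisfy
\[
|u(x)|\le C\|u\|_{L^2(E)}^{1-\omega(x)}\|u\|_{L^2(U)}^{\omega(x)},
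\]
locally uniformly in $U$.

\begin{lemma}\label{cross}
Let $\omega_i$ be an exponent for $(E_i,U_i)$, $1\le i\le k$. Suppose that a tensor-valued function
on $\prod E_i$ extends, in each variable separately, to a solution on $U_i$ bounded by $1$.
Then it extends to $\{\sum\omega_i(x_i)<1\}$ as a solution in every variable, with uniform
bounds on compact subsets.
\end{lemma}
\begin{proof}
The restriction of $L^2$ solutions from $U_i$ to $E_i$ is injective, and it factors through
arbitrarily many Hilbert--Schmidt maps. Hence these solutions have an orthogonal basis
$(e^i_l)$ that is orthonormal in $L^2(E_i)$, and the norms $n^i_l=\|e^i_l\|_{L^2(U_i)}\ge1$ satisfy
$\sum_l(n^i_l)^{-\delta}\le C_\delta$ for every $\delta>0$. In the product basis, the coefficients of the
function are bounded by $C/\max_in^i_{l_i}$. Since $|e^i_l(x)|\le C(n^i_l)^{\omega_i(x)}$, the expansion
converges on the stated set.
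\end{proof}

\begin{lemma}\label{expo}
Let $L$ be large and $\delta>0$. For small $\ell$ the following hold, also after any fixed
translation and dilation.
\begin{itemize}
\item[(a)] $\log^+|x|/\log L+C\delta$ is an exponent for $(B_{1-\delta},B_L)$.
\item[(b)] Let $E\Subset\R^n\setminus\{0\}$ be a fixed ball and $U=\{1/L<|x|<L\}$. Then, with
$\omega_0=C_E/\log L$, the function $\omega_0+(1-\omega_0)\big|\log|x|\big|/\log L+\delta$ is an exponent
for $(E,U)$.
\end{itemize}
\end{lemma}
\begin{proof}
On a fixed annulus, the weights $\pm\log|x|+\delta'\log^2|x|$ with small $\delta'>0$ satisfy H\"ormander's
condition strictly for $\Delta$. So the classical Carleman estimate \cite[Theorem 8.3.1]{Ho1},
\cite{BV} holds with these weights, uniformly for small $\ell$. It gives Hadamard's three spheres
inequality with an arbitrarily small loss in the exponent. This proves (a).

For (b), let $\|u\|_{L^2(U)}=1$ and $\|u\|_{L^2(E)}=s$. Let $s_1$ and $s_2$ be the norms of $u$ on two fixed
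nested shells containing $E$. Propagation of smallness gives $s_1\le Cs^cs_2^{1-c}$, with $c>0$
depending only on $E$. The three spheres inequality gives $s_2\le Cs_1^{1-C_E/\log L}$.
Hence $s_1\le Cs^{1-\omega_0}$, after increasing $C_E$. One more application of the three spheres
inequality proves (b).
\end{proof}

\subsection{Proof of Proposition~\ref{transfer}}
\emph{Step 1: mixed kernels.} Fix a ball $E$ with $3E\Subset\{x_n>0\}\setminus\overline{B_{11}}$. For $f_1,f_2,f_3$
supported in $2E$ and bounded by $1$, put
\[
v_i^j=\hat G_jf_i,\qquad\rho_j=q_jv_2^jv_3^j,\qquad u^j=\hat G_j(\rho_jv_1^j),\qquad
\mathbf G_j=\begin{pmatrix}0&\hat G_j\\ \hat G_j&\hat G_j\rho_j\hat G_j\end{pmatrix}.
\]
Off the diagonal, the columns of $\mathbf G_j$ solve the system $P_jv=0$, $P_ju=\rho_jv$ in $x$, and its
rows solve the same system in $y$. By (L), $\mathbf G_1=\mathbf G_2$ on $\B\times\B$, and $v_i^1=v_i^2$, $u^1=u^2$ on $\B$.
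The factor $h_j^4$ in the bound for $q_j$ cancels the denominators of the four Green functions.
Since $G_j\le Cd^{2-n}$ and $4(n-2)>n$, the kernels $\mathbf G_j$ are bounded, uniformly in $\ell$, on
compact sets off the diagonal.

Choose $a_1,\dots,a_n$ far inside the upper half-space, so that the functions $\log|x-a_i|$ are
coordinates on a neighborhood $\mathcal Q$ of $\overline{B_{10}}$ that is a cube in these coordinates.
For each $i$ take
\[
E_1=B(a_i+3Le_n,L),\quad U_1=\{1<|x-a_i|<L^2\},\quad E_2=B(a_i,1-\delta),\quad U_2=B(a_i,L).
\]
We have $\mathbf G_1$ on $U_1\times E_2$ and $\mathbf G_2$ on $E_1\times U_2$. Let $\delta'>0$. If $L$ is large and $\delta$ is small,
Lemmas~\ref{cross} and~\ref{expo} extend this kernel to
\[
x\in\mathcal Q,\qquad\log|y-a_i|<\log|x-a_i|-\delta' .
\]
By unique continuation, first in $x$ and then in $y$, the extension equals $\mathbf G_1$ where
$x,y\in\B$. We may also interchange the roles of $x$ and $y$. This gives $2n$ subsets of
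$\mathcal Q\times\mathcal Q$, which are convex in our coordinates. For small $\delta'$, any non-empty intersection of
two of them meets $\B\times\B$. So the extensions agree, and together they cover $|x-y|>C\delta'$.

Thus, for any $r_1>0$, we obtain on $\{|x-y|>r_1/4\}$ uniformly bounded extensions $\K$ of $\hat G$
and $\dot\K$ of $\hat G\rho\hat G$. By unique continuation the zero entry remains zero, and $\K$ is real
and independent of the $f_i$. With a formal variable $\varepsilon$ satisfying $\varepsilon^2=0$, the kernel
$\K+\varepsilon\dot\K$ is annihilated by $P_1-\varepsilon\rho_1$ in $x$, and by $P_2-\varepsilon\rho_2$ in $y$.

\emph{Step 2: the operators.} Let $\chi(x-y)$ vanish for $|x-y|\le r_1/2$ and equal $1$ for
$|x-y|\ge r_1$. Define
\[
Tu(y)=\int P_{1,x}(\chi\K)\,u(x)\,dx,\qquad T'\phi(x)=\int P_{2,y}(\chi\K)\,\phi(y)\,dy .
\]
The kernels are supported in $|x-y|\le r_1$, and for compactly supported functions
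\begin{equation}\label{tr}
\int Tu\;P_2\phi=\iint\chi\K\,P_1u\,P_2\phi=\int P_1u\;T'\phi .
\end{equation}
So $T$ and $T'$ preserve solutions. Since $\K$ is a fundamental solution on $\B$, they fix
solutions there. This proves (a).

The same construction with $\K+\varepsilon\dot\K$ gives an operator $T+\varepsilon\dot T$, with the same
properties relative to $P_j-\varepsilon\rho_j$. By unique continuation it maps $v_1^1+\varepsilon u^1$ to
$v_1^2+\varepsilon u^2$. Hence $Tv_i^1=v_i^2$ and
\begin{equation}\label{J}
J(f_1,f_2,f_3):=u^2-Tu^1=\dot Tv_1^1 .
\end{equation}
The form $J$ is symmetric and trilinear. By \eqref{tr}, the difference in (b) equals
$\int J\,P_2\phi$ when $W=v_1^1\otimes v_2^1\otimes v_3^1$.

\emph{Step 3: locality of $J$.} For $x\in E$, let $f_x$ be obtained by applying $P_1$ to $\hat G_1(x,\cdot)$
multiplied by a fixed cutoff, equal to $0$ near $\overline E$ and to $1$ outside $2E$. Then
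$\hat G_jf_x=\hat G_j(x,\cdot)$ outside $2E$. Fix $y\in B_8$ and set
$F(x_1,x_2,x_3)=J(f_{x_1},f_{x_2},f_{x_3})(y)$. By \eqref{J} and symmetry, $F$ is, in each variable
separately, the $\hat G_1$-potential of a bounded function supported in $\overline{B(y,r_1)}$.

Take $r_1$ much smaller than $r$. Lemmas~\ref{cross} and~\ref{expo}(b) then extend $F$ to a bounded
joint solution on $\{r/4<|x_i-y|<R\}^3$, where $R$ is fixed and $E\subset B(y,R)$. Let
$\chi_y\in C_c^\infty(B(y,r/2))$ equal $1$ on $B(y,r/3)$. Then
\[
F(x_1,x_2,x_3)=\int F(z_1,z_2,z_3)\prod_iP_1\big(\chi_y\hat G_1(x_i,\cdot)\big)(z_i)\,dz .
\]
Indeed, the formula in one variable holds for potentials when the other two variables lie
in $E$, and it persists by unique continuation in those two variables. Therefore
$|J(y)|\le C\sup_{B(y,r)^3}|W|$ for all finite linear combinations $W$ of the products
$\bigotimes_i\hat G_1(x_i,\cdot)$ with $x_i\in E$. These are dense among joint solutions, by the Poisson
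formula in each variable and Runge approximation. This proves (b). \qed

\section{Complex geometric optics}\label{s4}
In this section $P$ satisfies \eqref{near}, $\epsilon_0$ is small and $\sigma$ is large. A solution on all of
$\R^n$ is called \emph{entire}. We pass from weighted $L^2$ bounds to pointwise bounds, and to
gradient bounds, by interior estimates on balls of radius $1/\sigma$.

\subsection{Solutions with prescribed growth}
Write $s_\CC(x)=\max_{\nu\in\CC}\nu\cdot x$. The parameter $\theta$ is restricted as in Lemma~\ref{one}.

\begin{lemma}\label{solve}
Let $\CC\subset\{c_0\sigma\le|\nu|\le\sigma/c_0\}$ be compact. If $|f|\le\sigma^2e^{s_\CC+\theta\sigma\psi}$, then $Pu=f$ has a
solution on $\R^n$ with $|u|\lesssim\theta^{-C_n}e^{s_\CC+2\theta\sigma\psi}$.
\end{lemma}
\begin{proof}
For $d=c\theta/w$ we have $d|x|\le1+\theta\sigma\psi/2$. Take a $d$-net in $\CC$ with at most
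$C(\sigma^a/\theta)^n$ points, and let $e^{2\varphi}=\sum e^{2(\nu\cdot x+2\theta\sigma\psi)}$, summed over the net. Sum the
estimates of Lemma~\ref{one} and use duality. This gives a solution with
\[
\|e^{-\varphi}u\|\le C(\theta\sigma^3)^{-1/2}\|\mu^{-1/2}e^{-\varphi}f\|
\le C\theta^{-C_n}\sigma^{1/2}w^{1-\beta/2}w^{n/2}=C\theta^{-C_n}\sigma^aw^{n/2}.
\]
The pointwise estimate costs a factor $\sigma^{n/2}$, and $\sigma w=\sigma^a$.
\end{proof}

Suppose that $\gamma(0)=I$, and let $\zeta$ be null with $|\zeta|\asymp\sigma$. Then
$|Pe^{\zeta\cdot x}|\le C(\sigma+\sigma^2|x|)e^{\Re\zeta\cdot x}$. For fixed $\theta$, the lemma gives an entire solution
$v_\zeta$ with
\begin{equation}\label{plane}
|v_\zeta-e^{\zeta\cdot x}|\lesssim\sigma^{-1}e^{\Re\zeta\cdot x+\theta\sigma\psi}.
\end{equation}

\begin{lemma}\label{loc}
Let $z\in B_{10}$ and $0<\rho\le1$, and let $\tau\rho$ be large. If $Pv=0$ and $|v|\le e^{\tau|x-z|}$ on $B(z,\rho)$, then
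there is an entire solution $\tilde v$ such that
\[
|\tilde v-1_Sv|\le\tau^Ce^{-\tau\rho/2+3\tau|x-z|}\qquad\text{whenever }B(z,\rho/4)\subset S\subset B(z,\rho).
\]
\end{lemma}
\begin{proof}
Let $\chi=1$ on $B(z,\rho/2)$, with support in $B(z,3\rho/4)$. Then
$|P(\chi v)|\le C\tau^2e^{-\tau\rho/2+2\tau|x-z|}$. Correct $\chi v$ by Lemma~\ref{solve}, centered at $z$, with
$\sigma=\tau$ and $\CC=\{|\nu|=2\tau\}$.
\end{proof}

\begin{lemma}\label{dec}
Let $v$ be entire with $|v|\le e^{\tau|x|}$, where $\sigma\le\tau\le\sigma/c_0$. Then $v$ is a sum of
$\lesssim\theta^{-C_n}$ entire solutions $v_l$ with $|v_l|\lesssim\theta^{-C_n}e^{\phi_l+\theta\sigma\psi}$. For each $l$, either
$\phi_l=\nu_l\cdot x$ with $c_0\sigma/4\le|\nu_l|\le\tau$, or $\phi_l=c_0\sigma|x|$.
\end{lemma}
\begin{proof}
Suppose that $|v|\le e^{s_\CC+\theta\sigma\psi}$ with $\CC$ convex. A hyperplane $\{\nu_j=t\}$ meeting $\CC$ cuts it into
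halves $\CC_t^\pm$, with common section $\CC_t$. The maximum of $s_{\CC_t^+}$ and $s_{\CC_t^-}$ is $s_\CC$, and their
minimum is $s_{\CC_t}$. Let $\chi$ be the indicator function of $\{s_{\CC_t^+}>s_{\CC_t^-}\}$, mollified at scale $1/\sigma$.
Then $|P(\chi v)|\le C\sigma^2e^{s_{\CC_t}+\theta\sigma\psi}$. If the extreme points of $\CC_t$ satisfy $|\nu|\ge c_0\sigma/4$, then
Lemma~\ref{solve} yields entire solutions with
\[
v=v_t^-+v_t^+,\qquad|v_t^\pm|\lesssim\theta^{-C_n}\exp(s_{\CC_t^\pm}+2\theta\sigma\psi).
\]
For $t<t'$, the solution $v_{t'}^--v_t^-=v_t^+-v_{t'}^+$ obeys the same bound with
$\min(s_{\CC_{t'}^-},s_{\CC_t^+})$, which is the support function of $\CC\cap\{t\le\nu_j\le t'\}$. So we can cut $\CC$
into any number of parallel slabs while paying the loss only once.

Start with $\CC=\overline{B_\tau}$ and with $2^{-n-1}\theta$ in place of $\theta$. Cut into slabs of width $c\theta/w$ in the
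directions $j=1,\dots,n$ in turn. For $j<n$, the sections are unions of full chords parallel to
$e_n$, so their extreme points lie on $|\nu|=\tau$. For $j=n$, omit the cuts with $|t|<c_0\sigma/4$ in the
columns that meet $B_{c_0\sigma/4}$. Each final piece lies in $B_{c_0\sigma}$, or has diameter at most
$\sqrt n\,c\theta/w$ and lies outside $B_{c_0\sigma/4}$.
\end{proof}

The next lemma says that a solution has no frequencies off the characteristic set. We let
$\chi_w$ be a cutoff at scale $w$, equal to $1$ on $B_{w/2}$ and supported in $B_w$.

\begin{lemma}\label{ell}
Let $\zeta\in\C^n$, $|\zeta|\le C\sigma$, and $\mathsf p(\xi)=\gamma(0)(\zeta+i\xi)\cdot(\zeta+i\xi)$. Let $\mathsf m(\xi)$ be constant for
$|\xi|\ge C\sigma$, with $|\nabla^l\mathsf m|\le C_lw_1^l$, and suppose that $|\mathsf p|\ge c\sigma/w_1$ on $\supp\mathsf m$. If $Pu=0$ and
$|u|\le e^{\Re\zeta\cdot x}$ on $B_{2w}$, then
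\[
|\mathsf m(D)(\chi_we^{-\zeta\cdot x}u)(0)|\lesssim\sigma^{-1}.
\]
\end{lemma}
\begin{proof}
Let $k(-x)$ be the convolution kernel of $\mathsf m/\mathsf p$. This multiplier is the sum of a classical
symbol of order $-2$ at scale $\sigma$ and a function supported in $|\xi|\le C\sigma$ whose $l$th
derivatives are $O(w_1^{l+1}/\sigma)$. So $\sigma\|k\|_{L^1}+\|\nabla k\|_{L^1}\lesssim\sigma^{-1}$, and $k$ and $\nabla k$ are $O(\sigma^{-\infty})$ for
$|x|\ge w/2$. Up to $O(\sigma^{-\infty})$, the quantity in question is
\[
\int(\gamma-\gamma(0))\nabla u\cdot\nabla(\chi_we^{-\zeta\cdot x}k),
\]
and $|\gamma-\gamma(0)|\le w$ on $B_w$.
\end{proof}

\subsection{Three-wave packets}
Let $\sigma^{-1}(\zeta_1,\zeta_2,\zeta_3)$ range over a compact set of \emph{admissible} triples. This means that
the $\zeta_j$ are null, the real parts $\nu_j=\Re\zeta_j$ are linearly independent, and $\zeta_1,\zeta_2$ are not
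proportional. The sum of two null vectors is a submersion onto $\C^n$ at $(\zeta_1,\zeta_2)$. So for
$|\xi|\le c\sigma$ there are null vectors $\zeta_j(\xi)$, smooth at scale $\sigma$, with
\[
\zeta_j(0)=\zeta_j,\qquad\zeta_3(\xi)=\zeta_3,\qquad\sum\zeta_j(\xi)=\sum\zeta_j+i\xi .
\]
Let $f(x)=\int F(\xi)e^{i\xi\cdot x}d\xi$, with $F$ in a bounded subset of $C_c^\infty(\R^n)$. The function
\[
W_0(x_1,x_2,x_3)=\int F(\xi)\exp\Big(\sum\zeta_j(\xi/w_1)\cdot x_j\Big)d\xi
\]
is harmonic in each variable, and $W_0(x)=f(x/w_1)e^{(\zeta_1+\zeta_2+\zeta_3)\cdot x}$.

\begin{proposition}\label{packet}
Let $\gamma(0)=I$. There is $\eta>0$ such that, for small $\epsilon_0$ and large $\sigma$, there are a joint
solution $W$ on $\R^{3n}$ and a weight $\varphi$ with
\begin{gather*}
|W-\chi_wW_0|\lesssim\sigma^{-1}e^\varphi,\qquad|\chi_wW_0|\le C_N(1+|x|/w_1)^{-N}e^\varphi\quad\text{for all }N,\\
|\nabla_j\varphi-\nu_j|\le\sigma/100,\qquad
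\varphi(x,x,x)\le(\nu_1+\nu_2+\nu_3)\cdot x-7\eta\sigma\psi+C\quad\text{for }|x|\le50 .
\end{gather*}
\end{proposition}
\begin{proof}
Let $\Pi$ be the orthogonal projection in $\R^{3n}$ whose kernel is the diagonal. Let $\tilde\psi$ equal
$\psi$ on $[0,100]$, be smooth on $(0,\infty)$, and be constant on $[200,\infty)$. With $0<\eta\ll\kappa\ll1$, set
\[
\varphi=\sum_j\big(\nu_j\cdot x_j+\eta\sigma\psi(\langle x_j\rangle)\big)+\kappa\sigma\psi_1(\langle\Pi x\rangle)-10\eta\sigma\tilde\psi(\langle x\rangle).
\]
This has the two stated properties. Write $\bar\mu=\mu_1(\Pi x)$. We claim that
\begin{equation}\label{hor}
c\,\sigma^3\int\bar\mu\sum|f_j|^2\le\sum_{i<j}\|D_if_j-D_jf_i\|^2+\Big\|\sum D_j^*f_j\Big\|^2 .
\end{equation}

First normalize $\sigma=1$. For $\xi_j\in\R^n$, $z_j=i\xi_j-\nu_j$ and $c_j\in\C$, we have
\[
\sum|c_jz_j|^2\le C|\Pi(c_1z_1,c_2z_2,c_3z_3)|^2+C\sum|c_j\,z_j\cdot z_j|^2 .
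\]
Otherwise there is a sequence along which all three vectors $c_jz_j$ tend to one vector $e\ne0$,
and $|z_j\cdot z_j|/|z_j|\to0$. Then the $\xi_j$ are bounded, and in the limit each $z_j$ is a multiple of
$e$. This puts $\nu_1,\nu_2,\nu_3$ in the span of $\Re e$ and $\Im e$, which is impossible.

Apply this inequality to the Fourier transforms of $\bar\mu^{1/2}f_j$. By ellipticity, the norms of
$\sigma^{-1}\nabla_j^2(\bar\mu^{1/2}f_j)$ can be added on the left. The resulting estimate is stable under the
perturbations $\gamma-I=O(\epsilon_0)$, $\nabla_j\varphi-\nu_j=O(\kappa\sigma)$ and $\nabla^l\bar\mu=O(w_1^{-l}\bar\mu)$. Hence
\begin{equation}\label{korn}
\int\bar\mu\sum[f]_j^2\le C\int\bar\mu|\Pi Zf|^2+C\sigma^{-2}\int\bar\mu\sum|D_jf_j|^2 .
\end{equation}

Now use Lemma~\ref{basic}. As in Lemma~\ref{one}, the terms $\eta\sigma\psi(\langle x_j\rangle)$ absorb the errors that
contain $\epsilon_0$, as well as their own contributions to $e_{jj}$. The last two terms of $\varphi$ have Hessian
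at least $\sigma\bar\mu(c\kappa\Pi-C\eta)$, because $\mu(x)\le C\bar\mu$ for $|x|\le200$. By \eqref{neg} they contribute
$o(1)\sigma\bar\mu$ to $e_{ij}$. Since $\bar\mu=o(\sigma)$ and $\eta\ll\kappa$, \eqref{korn} proves \eqref{hor}.

Let $\mathsf d=\sum dx^j\wedge D_j$ act on $L^2(\R^{3n})\otimes\bigwedge\C^3$. The $D_j$ commute, so $\mathsf d^2=0$. The operator
$\mathsf d+\mathsf d^*$ is a symmetric first order perturbation of the one with $\varphi=0$, whose square is
$\sum P_{x_j}^2$. It is therefore self-adjoint on $H^2$. In particular, \eqref{hor} holds for all $L^2$ one-forms
$f$ with $\mathsf df,\mathsf d^*f\in L^2$ in the weak sense. Projecting test forms onto $\ker\mathsf d$ and using the
Hahn--Banach theorem as in \cite{Ho2}, we solve $\mathsf du=R$ for every closed $R$, with
$\|u\|\le C\sigma^{-3/2}\|\bar\mu^{-1/2}R\|$.

Integration by parts in $\xi$ gives
\[
|W_0|\le C_N(1+|x|/w_1)^{-N}\exp\Big(\sum\nu_j\cdot x_j+C|\Pi x|/w_1\Big),
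\]
with a factor $\sigma$ for each derivative. Also $C|\Pi x|/w_1\le\kappa\sigma\psi_1(|\Pi x|)+C'$, and $\sigma\psi\le1$ on $B_w$.
This proves the bound for $\chi_wW_0$. It also shows that $R=\mathsf d(e^{-\varphi}\chi_wW_0)$ is $O(\sigma^2w)$. On its
support $\bar\mu\ge c/(\sigma w^2)$. Thus $\|u\|\le C\sigma w^2w^{3n/2}$. Interior estimates for the elliptic operator
$\sum P_{x_j}$ give $|u|\lesssim\sigma^{-1}$. Take $W=\chi_wW_0-e^\varphi u$.
\end{proof}

We produce admissible triples with the quadratic map
\[
Q(z,t)=\big(2tz,\ t^2-z\cdot z,\ i(t^2+z\cdot z)\big),\qquad(z,t)\in\C^{n-2}\times\C,
\]
whose image is dense in the null cone. The three vectors $Q(\frac12e^{2\pi ij/3}e_1,1)$ have sum $3(0,1,i)$.
Omitting zero coordinates, their real parts are $(1,\frac34,0)$ and $(-\frac12,\frac98,\pm\frac{\sqrt3}8)$. These are
independent and have length $\frac54$. Rotating and scaling, we find that every null $\zeta\ne0$ has an
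admissible triple with
\begin{equation}\label{split}
\zeta_1+\zeta_2+\zeta_3=-\zeta,\qquad|\Re\zeta_j|=\tfrac5{12}|\Re\zeta| .
\end{equation}

\section{Induction on frequency}\label{s5}
\begin{proposition}\label{rigid}
Assume {\rm(L)}, with $q_j\in C^\alpha$ near $0$ and $q_j(0)\ne0$. If $r$ and then $\ell$ are small enough,
there is a $C^{1,1}$ local isometry $\Phi$ from $\hat g_2$ to $\hat g_1$, defined on $B_{1/2}$, such that $Tv=v\circ\Phi$
there for all solutions $v$ on $B_{10}$.
\end{proposition}

Normalize $q_j(0)=1$, and modify $\gamma_j$ outside $B_{10}$ so that \eqref{near} holds with room for the
translations below. Let $X_1$ solve $P_1X_1=0$ in $B_{10}$ with boundary value $x$. Put $X_2=TX_1$ and
$\Phi=X_1^{-1}\circ X_2$. If $\ell\to0$ and $v$ is a bounded sequence of solutions, then every limit of
$Tv-v$ is harmonic and vanishes on an open set. Hence
\begin{equation}\label{close}
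\|Tv-v\|_{C^{1,1/2}(B_9)}\le o(1)\sup_{B_{10}}|v|\qquad\text{as }\ell\to0 .
\end{equation}
So we may assume that $X_j$, $\Phi$ and $\Phi^{-1}$ are $\epsilon_0$-close to the identity in $C^{1,1/2}(B_8)$, and
that $q_j$ is $\epsilon_0$-close to $1$ in $C^\alpha$.

The situation is symmetric. In this section $(T,\Phi)$ stands for either $(T,\Phi)$ or $(T',\Phi^{-1})$.
We write $P,\gamma,q,X$ for the objects on its source side, $P',\gamma',q',X'$ for those on its target
side, and $T'$ for the other operator. Thus $TX=X'=X\circ\Phi$. For entire solutions, put
\[
\|v\|_{z,\tau}=\sup_x|v(x)|e^{-\tau|x-z|},\qquad
\mathsf N(y,\tau)=\sup\{|Tv(y)|:\|v\|_{\Phi(y),\tau}\le1\}.
\]
For $\sigma=2^j\sigma_0$, define
\[
R_{\sigma_0}=1,\qquad R_{2\sigma}=R_\sigma-2\sigma^{-1/2},\qquad p_\sigma=\epsilon(|X'|-R_\sigma)_+^\beta,\qquad\delta=\sigma^{-\alpha/4}.
\]
The functions $p_\sigma$ on the two sides correspond under $\Phi$. We prove by induction that, for
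both operators and all entire $v$,
\begin{equation}\tag{$\mathrm H_\sigma$}
|Tv(y)-v(\Phi(y))|\le\sigma^{-\alpha/4}e^{\sigma p_\sigma(y)}\|v\|_{\Phi(y),\sigma},\qquad y\in B_7 .
\end{equation}

The parameters are fixed in the following order. First comes a large power $K$ of $2$,
depending only on $n$. Then come $a$, $\eta$, a large $L$, $\epsilon$, $r$ and $\sigma_0$. The dilation $\ell$, and with it
$\epsilon_0$, is chosen last. By \eqref{close}, $(\mathrm H_{\sigma_0})$ then holds even without the exponential factor.

Assume now that the hypothesis holds up to $\sigma$, and write $p=p_\sigma$. The earlier stages give
\begin{equation}\label{low}
\mathsf N(y,\tau)\le2e^{2\tau p(y)},\qquad\tau\le\sigma .
\end{equation}

We use Proposition~\ref{transfer}(b) in the following form. Let $W$ be a packet centered at
$x_0\in B_3$, with frequencies $O(K\sigma)$, and put $\nu=\nu_1+\nu_2+\nu_3$. Let $P'v'=0$ in $B_7$, and suppose that
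$|v'|\le A\exp(-\nu\cdot(\Phi-x_0)+2\eta\sigma\psi(|\Phi-x_0|))$ outside $B_4$. Then
\begin{equation}\label{id}
\int_{B_5}q'\,v'\,T^{\otimes3}W=\int_{B_5}q\,W\,T'v'+O(Ae^{-c\sigma}).
\end{equation}
To see this, take $\phi=\chi v'$, where $\chi\in C_c^\infty(B_6)$ equals $1$ on $B_{11/2}$. All terms coming from
outside $B_5$ are $O(A\sigma^Ce^{CK(r+\epsilon_0)\sigma-c\eta\sigma})$.

\subsection{Raising the frequency}
\begin{lemma}\label{raise}
We have $\mathsf N(y,K\sigma)\lesssim e^{K^2\sigma p(y)}$ on $B_7$.
\end{lemma}
\begin{proof}
Suppose that $\mathsf N(\cdot,\tau)\le Ae^{E\sigma p}$ for both operators, where $\sigma\le\tau\le K\sigma/2$, $A\ge1$ and
$1\le E\le K^2$. We show that $\mathsf N(\cdot,2\tau)\lesssim A^3e^{3E\sigma p}$ for $T'$. Starting from $A=2$, $E=1$ and
$\tau=\sigma$, the lemma follows in $\log_2K$ steps.

Apply Lemma~\ref{dec} with $c_0=1/K$ and a fixed $\theta\ll\eta$. The pieces of the second kind are covered
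by the assumed bound. So it suffices to consider an entire $P'$-solution with
\[
|v'|\le e^\phi,\qquad\phi(y)=\nu\cdot(y-y_1)+\theta\sigma\psi(|y-y_1|),\qquad\sigma/4K\le|\nu|\le2\tau .
\]
Put $u=T'v'$, $\omega=\phi\circ\Phi^{-1}+3E\sigma p$ and $S=\max_{\overline{B_7}}|u|e^{-\omega}$. We must prove that $S\lesssim A^3$.

Outside $B_3$ we have $p\ge\epsilon\gg K(r+\epsilon_0)$, so the finite range of $T'$ gives $|u|e^{-\omega}\le C$ there. We
may therefore assume that the maximum is attained at some $x_0\in B_3$. Use affine coordinates with
$x_0=0$ and $\gamma(0)=I$. Put $\nu_0=\nabla\omega(0)$ and $\omega_0=\omega(0)$. Since $\theta$, $K^2\epsilon$ and $K\epsilon_0$ are small compared
with $\eta$,
\begin{equation}\label{taylor}
\omega(x)\le\omega_0+\nu_0\cdot x+\eta\sigma\psi,\qquad\sigma/5K\le|\nu_0|\le2.1\,\tau .
\end{equation}

The symbol $\mathsf p(\xi)=(\nu_0+i\xi)\cdot(\nu_0+i\xi)$ vanishes on the sphere $\{\xi\perp\nu_0,\ |\xi|=|\nu_0|\}$. At distance
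at least $1/w_1$ from it, $|\mathsf p|\ge c\sigma/w_1$. Cover the sphere by $\lesssim1$ balls of radius $C/w_1$ with centers
$\xi_l$ on it, and take a partition of unity. Lemma~\ref{ell}, applied to the complementary multiplier,
gives
\[
|u(0)|\lesssim w_1^{-n}\max_l\Big|\int\chi_wu\,e^{-(\nu_0+i\xi_l)\cdot x}f_l(x/w_1)\,dx\Big|+\sigma^{-1}Se^{\omega_0},
\]
where the Fourier transforms of the $f_l$ are bounded in $C_c^\infty$.

Let $W_l$ be the packet associated with $f_l$ and with the triple \eqref{split} for $\zeta=\nu_0+i\xi_l$. By
\eqref{taylor}, $|u|e^{\varphi(x,x,x)}\le CSe^{\omega_0-6\eta\sigma\psi}$. Using also the H\"older continuity of $q$, we obtain
\[
Se^{\omega_0}=|u(0)|\lesssim w_1^{-n}\max_l\Big|\int_{B_5}q\,W_l\,u\Big|+\sigma^{-\alpha}Se^{\omega_0}.
\]
The last term is absorbed when $a$ is small.

The weight $\varphi$ of $W_l$ is $\tau$-Lipschitz in each variable, since $\frac5{12}\cdot2.1+\frac1{100}<1$. Applying the
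assumed bound in one variable at a time, we get
\[
|T^{\otimes3}W_l(y)|\le CA^3e^{3E\sigma p(y)+\varphi(x,x,x)},\qquad x=\Phi(y).
\]
By \eqref{taylor}, $|v'\,T^{\otimes3}W_l|\le CA^3e^{\omega_0-6\eta\sigma\psi}$. So \eqref{id} gives $|\int_{B_5}qW_lu|\le CA^3e^{\omega_0}w^n$.
Hence $S\lesssim A^3$.
\end{proof}

\subsection{Improving the accuracy}
Fix a point $y_0$ with $|X'(y_0)|\le R_\sigma-\sigma^{-1/2}$. Choose affine coordinates on the two sides such that
\begin{equation}\label{norm}
y_0=0,\qquad\Phi(0)=0,\qquad D\Phi(0)=I,\qquad\gamma(0)=I .
\end{equation}
Then $p=0$ and $|\Phi(y)-y|\lesssim\sigma^{-3/2}$ on $B_{2w}$. Let $\zeta$ be null, with $c\sigma\le|\Re\zeta|\le\sigma/2$. By
$(\mathrm H_\sigma)$ and \eqref{plane},
\begin{equation}\label{Tv}
Tv_\zeta=e^{\zeta\cdot y}(1+O(\delta))\quad\text{on }B_{2w}.
\end{equation}
Test $P'Tv_\zeta=0$ against a bump function at scale $1/\sigma$. This gives $\gamma'(0)\zeta\cdot\zeta=O(\delta\sigma^2)$ for all
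such $\zeta$. Consequently
\begin{equation}\label{conf}
\gamma'(0)\text{ is within $O(\delta)$ of a scalar matrix.}
\end{equation}

\begin{lemma}\label{acc}
$(\mathrm H_{2\sigma})$ holds at $y_0$.
\end{lemma}
\begin{proof}
\emph{Step 1: a symbol.} Let $y\in B_{2w}$. By Lemma~\ref{raise} and the Hahn--Banach theorem, there is a
measure $\pi_y$ with
\[
\int e^{K\sigma|x-\Phi(y)|/2}\,d|\pi_y|\lesssim1
\]
such that $Tv(y)=\int v\,d\pi_y$ for entire solutions $v=o(e^{K\sigma|x|/2})$. We choose $\pi_y$ to depend measurably
on $y$. The function
\[
t_y(\zeta)=\int e^{\zeta\cdot(x-\Phi(y))}d\pi_y(x)
\]
is holomorphic and $\lesssim1$ for $|\Re\zeta|<K\sigma/2$. For $\zeta$ as in \eqref{Tv}, the estimate \eqref{plane} gives
\begin{equation}\label{ty}
|e^{-\zeta\cdot\Phi(y)}Tv_\zeta(y)-t_y(\zeta)|\lesssim\sigma^{-1},\qquad t_y(\zeta)=1+O(\delta).
\end{equation}
We shall use the following consequence of the three circles theorem, valid for large $K$.
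\begin{itemize}
\item[($*$)] If a holomorphic function is $\lesssim1$ on a ball of radius $c\sqrt K$ and $\lesssim\delta^2$ on a fixed small
ball, then it is $\lesssim\delta^{3/2}$ on a fixed large ball.
\end{itemize}
The fixed balls below depend only on $n$, and so does $K$.

\emph{Step 2: an averaged functional equation.} Fix an even $F\in C_c^\infty$ that equals $1$ on $B_1$, with
$f$ as before. Put
\[
\bar t(\zeta)=F(w_1D_y)\big(\chi_wt_y(\zeta)\big)\big|_{y=0}=(2\pi w_1)^{-n}\int\chi_w\,t_y(\zeta)f(y/w_1)\,dy .
\]
For $\lambda,\lambda'\in\C^{n-1}$, let $\zeta^\vartheta=\sigma Q(\lambda\cos\vartheta+\lambda'\sin\vartheta)$. The sum $\zeta^\vartheta+\zeta^{\vartheta+\pi/2}$ does not depend on
$\vartheta$. At $\lambda=\frac14(0,1)$ and $\lambda'=\frac14((1+i)e_1,0)$ we have
\[
\Re\zeta^\vartheta=\tfrac\sigma{16}(2\cos\vartheta\sin\vartheta\,e_1,\ \cos^2\vartheta,\ -2\sin^2\vartheta).
\]
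Three such vectors are independent when the angles are distinct modulo $\pi$. So, for $(\lambda,\lambda')$ in a
fixed small ball, the triples $(-\zeta^{\pi/8},-\zeta^{5\pi/8},\zeta^\vartheta)$ with $\vartheta=0$ and $\vartheta=\pi/4$ are admissible.

Apply \eqref{id} to the corresponding packets, with $v'=Tv_{\zeta^{\vartheta+\pi/2}}$ and with $\theta\ll\eta$ in \eqref{plane}. Up to
errors $\lesssim\sigma^{-1}w^n$, the right side equals $\int qf(x/w_1)$, for both values of $\vartheta$. On the left, the
region $|y|\ge w/2$ contributes such an error. This follows from $(\mathrm H_\sigma)$, Proposition~\ref{packet} and
$p(y)\le C\epsilon|y|^\beta$. On $B_w$ we may replace $T^{\otimes3}W$ by $\int W_0\,d\pi_y^{\otimes3}$. With the same error, the left side
is therefore
\[
\int\chi_wq'\,t_y(\zeta^\vartheta)\,t_y(\zeta^{\vartheta+\pi/2})\,\tilde f(y)\,dy,
\]
where
\[
\tilde f(y)=\int F(\xi)\,t_y(\zeta_1(\xi/w_1))\,t_y(\zeta_2(\xi/w_1))\,e^{i\xi\cdot\Phi(y)/w_1}d\xi=f(y/w_1)+O(\delta)
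\]
does not depend on $\vartheta$. Subtract the two identities, and use $t_y=1+O(\delta)$ and $q'=q'(0)+O(\delta)$.
We find that
\[
|\bar t(\zeta^0)+\bar t(\zeta^{\pi/2})-\bar t(\zeta^{\pi/4})-\bar t(\zeta^{3\pi/4})|\lesssim\delta^2 .
\]
By ($*$), the same expression is $\lesssim\delta^{3/2}$ on a fixed large ball. Setting $\lambda'=0$ gives
\begin{equation}\label{avg}
|\bar t(\zeta)+\bar t(0)-2\bar t(\zeta/2)|\lesssim\delta^{3/2},\qquad\zeta=\sigma Q(\lambda),\ \ |\lambda|\le C_n .
\end{equation}

\emph{Step 3: removing the average.} Write $1-F(w_1\xi)=\mathsf m_0+\mathsf m_1+\dots+\mathsf m_n$. Here $\mathsf m_0$ is supported
in $|\xi|\ge\sigma$ and equals $1$ for $|\xi|\ge2\sigma$. For $j\ge1$, the function $\mathsf m_j$ is supported where $|\xi|\le2\sigma$ and
$|\xi_j|\ge c|\xi|\ge c/w_1$. For null $\zeta$ with $|\zeta|\le\sigma$, \eqref{conf} shows that the symbol $\mathsf p$ of $P'$ is a multiple of
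\[
2i\zeta\cdot\xi-|\xi|^2+O(\delta\sigma^2).
\]
If $\Re\zeta$ is close to $\sigma e_j/4$, then $|\mathsf p|\ge c\sigma/w_1$ on the supports of $\mathsf m_j$ and $\mathsf m_0$. For these $\zeta$,
Lemma~\ref{ell} and \eqref{ty} show that $\mathsf m_j(D_y)(\chi_wt_y(\zeta))|_{y=0}$ is $\lesssim\sigma^{-1/2}\le\delta^2$, and likewise for $\mathsf m_0$.
Each of these functions is holomorphic and $\lesssim1$ for $|\Re\zeta|<K\sigma/2$. Since $Q$ has dense image, ($*$)
applies after composing with $\sigma Q$. Summing over $j$, we see that \eqref{avg} also holds with $t_0$ in
place of $\bar t$.

The argument is invariant under rotations. So the estimate holds for all null $\zeta$ with
$|\zeta|\le A\sigma$, where $A=A(n)$ is as large as we wish. Cauchy's inequalities give
\begin{equation}\label{mom}
\Big|\int(\zeta\cdot x)^k\,d\pi_0\Big|\lesssim\delta^{3/2}\,k!\,(A\sigma)^{-k},\qquad\zeta\text{ null},\ |\zeta|=1,
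\end{equation}
uniformly for $k\ge2$. We have $\int d\pi_0=1$, since $T1=1$. Next, approximate $X$ by an entire solution,
using Lemma~\ref{loc} with $\rho=1$ and $\tau=\sigma$. Since $TX(0)=X(0)$ and $X\in C^{1,1/2}$, we get
$|\int x\,d\pi_0|\lesssim\sigma^{-3/2}$. So \eqref{mom} also holds for $k=1$.

\emph{Step 4: general solutions.} Let $v$ be entire with $|v|\le e^{3\sigma|x|}$, and put $R=(\log\sigma)/6\sigma$. Let
$\mathsf h$ be harmonic in $B_R$ and equal to $v$ on $\p B_R$. Then $|v-\mathsf h|\le CR^2\sigma^{3/2}\lesssim\sigma^{-1/2}$.

For $1\le k\le3\sigma R$, the homogeneous parts of $\mathsf h$ satisfy $|\mathsf h_k|\le Ck^n(3e\sigma|x|/k)^k$. The sum of the parts
of higher degree is $O(\sigma^{-1/2})$ on $B_{R/10}$. By Schur orthogonality on $SO(n)$, each $\mathsf h_k$ is a
superposition of the polynomials in \eqref{mom}, with total mass at most $C_n^k\sup_{|x|=1}|\mathsf h_k|$. For large
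$A$ it follows that
\[
\sum_{1\le k\le3\sigma R}\Big|\int\mathsf h_k\,d\pi_0\Big|\lesssim\delta^{3/2}.
\]
Both $v$ and $\sum_{k\le3\sigma R}\mathsf h_k$ are $\lesssim e^{3\sigma|x|}$. So their integrals against $|\pi_0|$ outside $B_{R/10}$ are
$\lesssim\sigma^{-1}$ when $K$ is large. Altogether,
\[
|Tv(0)-v(0)|\lesssim\delta^{3/2}=\sigma^{-3\alpha/8}.
\]
For small $a$ and large $\sigma_0$, this is at most $(2\sigma)^{-\alpha/4}$.
\end{proof}

\subsection{Restoring the bound outside}
Lemma~\ref{raise} has multiplied the exponent $p$ by $K^2$. If this loss accumulated, the region where
$(\mathrm H_\sigma)$ is useful would shrink to nothing. We remove it with waves whose frequency decreases
away from that region.

\begin{lemma}\label{out}
$(\mathrm H_{2\sigma})$ holds at every $y\in B_7$ with $s:=|X'(y)|-R_{2\sigma}\ge\sigma^{-1/2}$.
\end{lemma}
\begin{proof}
Since $\sigma s^\beta\ge\sigma^{1/4}$, it suffices to prove that
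\begin{equation}\label{goal}
\mathsf N(y,2\sigma)\le\sigma^Ce^{\epsilon\sigma s^\beta}.
\end{equation}
For $s\ge1/(100L)$, this follows from the finite range of $T$, as $r$ is chosen after $\epsilon$ and $L$.
So let $s<1/(100L)$.

\emph{Step 1: rescaling.} Move $X'(y)$ a distance $10s$ towards the origin, and call the resulting
point $X'(y_0)$. Take the coordinates \eqref{norm} at $y_0$, and rescale them so that $s$ becomes the
unit of length. Then $|y|$ is close to $10$, and $p=0$ on $B_7$. With $c_0$ small, depending only on $n$,
put
\[
\Sigma=\sigma s,\qquad\vartheta=\epsilon s^{\beta-1},\qquad\theta=c_0\vartheta,\qquad\epsilon_1=C_L(\epsilon_0s^{1/2}+\delta).
\]
The exponent in \eqref{goal} is $\vartheta\Sigma$. On $B_{5L}$, the map $\Phi$ is $\epsilon_1$-close to the identity. By \eqref{conf},
$\gamma$ and a multiple of $\gamma'$ are $\epsilon_1$-close to $I$ in $C^{0,1}$ there. Since $s\ge\sigma^{-1/2}$ and $a$ is small, the ratio
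$\epsilon_1/\theta$ is as small as we wish.

For $z\in B_{4L}$ and $\|v\|_{z,t}\le1$, Lemma~\ref{raise} and \eqref{low} give
\begin{align}
|Tv(z)|&\le\sigma\exp(C_LK^2\vartheta\Sigma),&&t\le K\Sigma/2,\label{b1}\\
|Tv(z)|&\le\sigma\exp(\theta\Sigma),&&t\le K\Sigma/2,\ |z|\le7,\label{b2}\\
|Tv(z)|&\le2\exp(\theta\Sigma+C_nt\vartheta|z|^\beta),&&t\le\Sigma/2.\label{b3}
\end{align}

Let $x^*=x/|x|^2$. On $1/2<|x|<4L$, each of $P$ and $P'$ has a positive solution that is $C_L\epsilon_1$-close to
$|x|^{2-n}$ in $C^1$. Divide by it and pass to the variable $x^*$. For the Laplacian this is the Kelvin
transform. Hence the new operators extend to ones that satisfy \eqref{near} with $C_L\epsilon_1$ in place of
$\epsilon_0$. The results of Sections~\ref{carl} and~\ref{s4} apply to them with the parameters $\Sigma$ and $\theta$.

\emph{Step 2: decomposition.} Let $v$ be entire with $\|v\|_{y,3\Sigma}\le1$. In the variable $x^*$, apply
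Lemma~\ref{loc} on $B(y^*,1/20)$ and then Lemma~\ref{dec}. Transforming back, we obtain at most $\sigma^C$ solutions
$v_l$ of $Pv_l=0$ on $1\le|x|<4L$, with $|v_l|\le\sigma^Ce^{\phi_l+2\theta\Sigma}$ and
\begin{equation}\label{rem}
\Big|v-\sum v_l\Big|\le\sigma^Ce^{-c_n\Sigma+C_n\Sigma|x-y|}\quad\text{on }B(y,1).
\end{equation}
Here $\phi_l=\nu_l\cdot(x^*-y^*)$ with $c_0\Sigma/4\le|\nu_l|\le C_n\Sigma$, or $\phi_l=c_0\Sigma|x^*-y^*|$. In both cases
$|\nabla\phi_l|\le C_n\Sigma|x|^{-2}$.

Let $2\le|z|\le3L$. Call $t\in[c_0\Sigma/L^2,C_n\Sigma]$ \emph{allowed} at $z$ if $|\nabla\phi_l|\le t$ on $B(z,1)$. The largest value,
$t_*=C_n\Sigma$, is always allowed. Let $v_l^{z,t}$ be the entire solution obtained from $v_l|_{B(z,1)}$ by
Lemma~\ref{loc}, applied in the unscaled variables. Then
\[
\|v_l^{z,t}\|_{z,3t}\le\sigma^Ce^{\phi_l(z)+2\theta\Sigma}.
\]
If $z,z'\in B(z_0,1/50)$, the same lemma with $S=B(z_0,1/2)$ gives
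\[
\|v_l^{z,t}-v_l^{z',t'}\|_{z_0,3t_*}\le\sigma^C\exp\big(\phi_l(z_0)+2\theta\Sigma-\min(t,t')/3\big).
\]
Recall that $\vartheta\le\epsilon$, and that $\epsilon$ is chosen after $K$ and $L$. So \eqref{b1} yields
\begin{equation}\label{cons}
|Tv_l^{z,t}(z_0)-Tv_l^{z',t'}(z_0)|\le e^{\phi_l(z_0)-c\Sigma}.
\end{equation}
In the same way, \eqref{rem} and \eqref{b1} give $|Tv(y)-\sum_lTv_l^{y,t_*}(y)|\le1$. It remains to bound each
term of this sum.

\emph{Step 3: the individual terms.} If $\phi_l=c_0\Sigma|x^*-y^*|$, then $t=c_0\Sigma$ is allowed at $y$. By \eqref{cons}
and \eqref{b3}, the term is at most $\sigma^C\exp(C_nc_0\vartheta\Sigma)$.

Otherwise, take a fixed partition of unity $\chi_z$ on $2\le|x|\le3L$, with $\supp\chi_z\subset B(z,1/100)$, and set
$U=\sum_z\chi_zTv_l^{z,t_*}$. By \eqref{cons} and interior estimates, $|P'U|\le e^{\phi_l}$. Moreover, $U(z)$ differs from
$Tv_l^{z,t}(z)$ by at most $e^{\phi_l(z)}$, for every allowed $t$.

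On the inner shell $2\le|z|\le6$ we use \eqref{b2}. On the outer shell $L\le|z|\le3L$ the value $t=C_n\Sigma/L^2$
is allowed, and we use \eqref{b3}. On both shells we obtain
\[
|U|\le\sigma^C\exp\big(\phi_l+C_n(c_0+L^{\beta-2})\vartheta\Sigma\big).
\]
The function $\phi_l$ is linear in $x^*$. Cut off the transform of $U$ within the two shells, and apply
Lemma~\ref{one} with $\nu=-\nu_l$. The convex part of the weight costs at most $e^{2\theta\Sigma}$. Since $\phi_l(y)=0$, we get
\[
|U(y)|\le\sigma^C\exp\big(C_n(c_0+L^{\beta-2})\vartheta\Sigma\big).
\]
For small $c_0$ and large $L$, these bounds prove \eqref{goal}.
\end{proof}

\subsection{Conclusion of the local argument}
\begin{proof}[Proof of Proposition~\ref{rigid}]
By Lemmas~\ref{acc} and~\ref{out}, $(\mathrm H_\sigma)$ holds for all $\sigma=2^j\sigma_0$. Also $R_\sigma\ge3/4$ when $\sigma_0$ is large.
Letting $\sigma\to\infty$ gives $Tv=v\circ\Phi$ on $B_{1/2}$, for entire solutions of exponential growth. Lemma~\ref{loc}
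with $\rho=1$ and $\tau\to\infty$ extends this to all solutions on $B_{10}$.

By \eqref{conf}, the push-forward $\Phi_*\gamma_2$ equals $k\gamma_1$ for a scalar function $k\in W^{1,2}$. The coordinates
$X_1$ solve both $\dv\gamma_1\nabla X_1=0$ and $\dv k\gamma_1\nabla X_1=0$. Hence $k$ is constant. Since $\Phi={\rm id}$ and
$\gamma_1=\gamma_2$ on an open subset of $\B$, we have $k=1$. As $n\ge3$, this means that $\Phi$ is an isometry. It lies
in $W^{2,p}$ for all finite $p$, and the transformation law of the Christoffel symbols shows that its
second derivatives are bounded.
\end{proof}

\begin{lemma}\label{dens}
Assume {\rm(L)}, with $q_j$ continuous almost everywhere and with $r$ and $\ell$ small. If $Tv=v\circ\Phi$ on
$B_{1/2}$ for all solutions $v$ on $B_{10}$, then $\Phi_*q_2=q_1$ almost everywhere near $0$.
\end{lemma}
\begin{proof}
Let $x_0\in B_{1/8}$ be a point of continuity of $\Phi_*q_2-q_1$. Take a plane wave $v_\zeta$ and a packet $W$ for
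the triple \eqref{split}, both centered at $x_0$, with $\int f=1$. Use Proposition~\ref{transfer}(b) with
$\phi=\chi Tv_\zeta$, where $\chi\in C_c^\infty(B_{1/2})$ equals $1$ on $B_{1/3}$. As in \eqref{id},
\[
\int_{B_{1/4}}(\Phi_*q_2-q_1)\,W\,v_\zeta=O(e^{-c\sigma}).
\]
Divide by $w_1^n$ and let $\sigma\to\infty$.
\end{proof}

\section{Proof of Theorem 1}\label{s6}
\emph{Step 1: a maximal isometry.} Put $I_j(x)=\hat G_j(x,\cdot)|_{\E_0}$. Unique continuation and the
singularity of the Green function show that $I_j$ is injective on $\N_j$. A \emph{matching} is a
connected open set $O$, with $\E\subset O\subset\N_1$, together with a $C^{1,1}_{\rm loc}$ local isometry
$\Phi:(O,\hat g_1)\to(\N_2,\hat g_2)$ such that
\[
I_2\circ\Phi=I_1,\qquad\Phi^*q_m^{(2)}=q_m^{(1)}.
\]
The identity on $\E$ is a matching. Matchings are injective and agree on overlaps, so there is a
largest one, $(O,\Phi)$. By \eqref{start} and unique continuation in one variable at a time, $\Phi$
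identifies $\hat G_1$ with $\hat G_2$, and $\HH_1[q_m^{(1)}]$ with $\HH_2[q_m^{(2)}]$, for all sources in $O$.

Suppose that $O\ne\N_1$. Choose a small coordinate ball $\B\subset O$ that touches $\p O$ at a point $x_0\in\N_1$.
The $\hat g_2$-distance $d(x)$ from $\Phi(x)$ to $\p\N_2$ is Lipschitz on $\B$. We claim that its limit at $x_0$ is
positive.

If not, let $x_l\to x_0$ along the radius of $\B$. Then $d(x_l)\le C|x_l-x_0|$, so the balls of radius
$c\,d(x_l)$ about $x_l$ lie in $\B$. They are mapped isometrically onto balls about $\Phi(x_l)$. Rescale by
$d(x_l)$. The first balls converge to a Euclidean ball. By the boundary behavior of $h_2$, the second
balls converge to a ball in the half-space with the metric
\[
x_n^{4/(n-2)}dx^2=d\rho^2+c\rho^{4/n}dx'^2 .
\]
This metric is nowhere flat, which is a contradiction.

Thus $\Phi(x)$ converges to some $y_0\in\N_2$ as $x\to x_0$ in $\B$. Since $\Phi$ is injective and fixes $\E$, we have
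$y_0\notin\overline{\E_0}$. The transformation law of the Christoffel symbols bounds the second derivatives of
$\Phi$ on $\B$ near $x_0$. So $\Phi|_\B$ extends to a $C^{1,1}$ diffeomorphism between neighborhoods of $x_0$ and $y_0$.
Use it to identify charts, and shrink $\B$. Then (L) holds with $q_j=q_m^{(j)}$.

Proposition~\ref{rigid} and Lemma~\ref{dens} give an isometry between neighborhoods of $x_0$ and $y_0$ that
preserves these densities. For $f$ supported in $\E_0$ we have $T\hat G_1f=\hat G_2f$, by unique continuation
from $\B$. So this isometry identifies $I_1$ with $I_2$, and it enlarges the matching. Hence $O=\N_1$. The
same argument with the indices interchanged produces the inverse of $\Phi$.

Put $c=h_1/(h_2\circ\Phi)$. Then $\Phi^*g_2=c^{4/(n-2)}g_1$, and $u\mapsto c\,u\circ\Phi$ intertwines the linearized
equations. This is the part of \eqref{gauge} that is linear in $z$. Since $\Phi={\rm id}$ and $c=1$ on $\E$, the map
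$\Phi$ takes $M_1^{\rm int}$ onto $M_2^{\rm int}$. For $k\ge2$, the coefficient of $z^k$ in \eqref{gauge} is equivalent to
\begin{equation}\label{qk}
\Phi^*q_k^{(2)}=q_k^{(1)}.
\end{equation}
We know this for $k\le m$.

\emph{Step 2: the higher coefficients.} Let $k>m$, and assume \eqref{qk} for all smaller indices. The
substitution $u\mapsto c\,u\circ\Phi$ preserves the linear energy of compactly supported functions. It
therefore intertwines the Dirichlet inverses on $M_j$. It also maps $G_2f$ to $G_1f$ for sources in $\E$.
So the terms $R_k$ in \eqref{lin} agree on the traces of these functions. Polarization gives
$\HH_1[q_k^{(1)}]=\HH_2[q_k^{(2)}]$ for sources in $\E$.

Let $O'$ be the largest connected open set containing $\E$ on which \eqref{qk} holds almost everywhere.
By unique continuation, the equality of the forms extends to sources in $O'$. If $O'\ne\N_1$, take a
touching ball and identify charts by $\Phi$. Then (L) holds with $P_1=P_2$, and $T$ is the identity on
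solutions by unique continuation. Lemma~\ref{dens} enlarges $O'$, which is a contradiction. This proves
\eqref{qk} for all $k$.

\emph{Step 3: the measured boundary.} We have $\Phi={\rm id}$, $c=1$ and $dc=0$ on the base of the cap. For
$f\in\mathcal F_\Gamma$, the solutions $v_f^{(1)}$ and $c\,v_f^{(2)}\circ\Phi$ therefore have the same Cauchy data there. Hence
\[
v_f^{(1)}=c\,v_f^{(2)}\circ\Phi\quad\text{in }M_1^{\rm int}.
\]
These identities determine $c$ and $\Phi$ uniquely. Indeed, evaluations of the functions $v_f^{(2)}$ at
distinct interior points are not proportional, by the argument that gave the injectivity of
$I_2$. So $c$ and $\Phi$ do not depend on where the cap was attached. It can be attached at any point
of $\Gamma$, and the remaining assertions follow. \qed

\section{Proof of Theorem 2}\label{s7}
If both linear terms vanish, then the coefficient of $z$ in \eqref{gauge} gives $\Delta_{g_1}c=0$. The function
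$c-1$ has zero Cauchy data on $\Gamma$, so $c=1$ by unique continuation. Thus $\Phi$ is an isometry of the
interiors, and $V^{(2)}(\Phi(x),z)=V^{(1)}(x,z)$. It extends to the metric completions, which are $M_1$
and $M_2$. \qed

\end{document}
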